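\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{paragr}{}[section]
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Polynomial Flows on Finsler Spheres with Two Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measure-preserving flow with polynomial bounds on divergence and recurrence is isomorphic to the geodesic flow of a smooth Finsler two-sphere with exactly two closed geodesics. It is also isomorphic to the Reeb flow of a smooth convex hypersurface in $\R^4$ with exactly two closed orbits. This applies to horocycle flows, so such geodesic flows can be mixing with Lebesgue spectrum.
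\end{abstract}

\maketitle

\section{Introduction}

\begin{paragr}\textbf{Flows with Two Closed Orbits.}
A Reeb flow on a closed three-manifold has at least two closed orbits \cite{CH16}. When it has exactly two, its periods, rotation numbers and volume are related as on an irrational ellipsoid or one of its quotients \cite{CHHL23}, and its entropy is zero \cite{Ka80}. Nevertheless, in 1973 Katok \cite{Ka73} found Finsler metrics on $S^2$ with two closed geodesics and an ergodic geodesic flow; see also \cite{AGZ22}. We study which measure-preserving flows occur in this way.
\end{paragr}

\begin{paragr}\textbf{Smooth Realization.}
This is a Hamiltonian form of the smooth and nonstandard realization problems, which go back to von Neumann \cite[Problems 7.7 and 7.8]{FK04}. For transformations, zero entropy alone does not guarantee a smooth model \cite{Op26}. The conjugation method of Anosov and Katok \cite{AK70} realizes Liouville rotations \cite{FSW07} and suitable circular systems \cite{FW15}. These systems are very rapidly approximated by periodic ones, and none is mixing.
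\end{paragr}

\begin{paragr}\textbf{Mixing Pseudo-Rotations.}
The return map of a flow with two closed orbits is a pseudo-rotation, and for many rotation numbers such maps are rigid \cite{Br15}, \cite{AFLXZ20}. Very recently Wang, Yu and Zhou \cite{WYZ26} constructed smooth mixing pseudo-rotations of the disc. They also announce, with proofs to appear elsewhere, convex hypersurfaces in $\R^4$ with two closed orbits and a mixing Reeb flow. Their construction is random and does not prescribe the isomorphism class.

Three ideas used below appear in \cite{WYZ26}: keeping the rotation fixed, changing the conjugacy by one factor at a time along a tower so that common factors cancel, and replicating shears. The use of commutators to localize diffeomorphisms is familiar from work on distortion \cite{CF06}, \cite{Av08}. We prove the versions that we need.
\end{paragr}

\begin{paragr}\textbf{Our Result.}
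We prescribe the flow up to isomorphism. Theorem~\ref{T:main} realizes every \emph{polynomial flow} (Definition~\ref{D:poly}) on a Finsler two-sphere and on a convex hypersurface in $\R^4$. Both are $C^\infty$, have exactly two closed orbits, and can be taken $C^2$-close to round. Horocycle flows and Diophantine linear flows on tori of any dimension are polynomial.

The proof has two parts. Any sufficiently coarse permutation along a family of Legendrian arcs can be carried out by a $C^\infty$-small perturbation (Theorem~\ref{T:move}). Five such permutations approximate any sufficiently regular map that almost commutes with the linear flow (Theorem~\ref{T:five}).
\end{paragr}

\section{Polynomial Flows}

\begin{paragr}\textbf{Approximate Continuity.}
A map $\Phi$ from a metric probability space to a metric space is \textbf{$(\delta,\delta',\epsilon)$-continuous} when there is an exceptional set of measure at most $\epsilon$ outside of which $d(p,p')\le\delta$ implies $d(\Phi p,\Phi p')\le\delta'$. When measure-preserving maps are composed, the measures of the exceptional sets add.

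Distributing binary digits among $d$ coordinates defines an isomorphism $\iota:[0,1)\to[0,1)^d$. For some $C=C(d)$ and all $N\ge2$, both $\iota$ and $\iota^{-1}$ are $(N^{-C},N^{-1},N^{-1})$-continuous.
\end{paragr}

\begin{paragr}\textbf{The Class of Flows.}
\begin{definition}\label{D:poly}
A flow is \textbf{\emph{polynomial}} when it is isomorphic to a special flow $(Z,\zeta_t)$ of the following kind. The base $T$ is an invertible transformation of $[0,1)$ preserving Lebesgue measure, the roof $\varrho$ is bounded above and away from zero, and for some integer $C$, all $N\ge2$ and all $0<|j|\le N$,
\begin{enumerate}
\item[(P1)] $T^j$ and $\varrho$ are $(N^{-C},N^{-1},N^{-1})$-continuous; and
\item[(P2)] the set $\{z:|T^jz-z|\le N^{-C}\}$ has measure at most $N^{-1}$.
\end{enumerate}
\end{definition}
We regard $Z$ as the region under $\varrho$, with the Euclidean metric and normalized area. Ergodicity is not assumed.
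\end{paragr}

\section{Ellipsoids and Katok Spheres}

\begin{paragr}\textbf{Coordinates.}
Let $\alpha\in(0,1)$ be irrational and let $\T=\R/\Z$. On $\mathbb{C}^2$ put $I=\pi|z_1|^2$ and $I'=\pi|z_2|^2$. On $T^*S^2$ let $I$ be $2\pi$ times the angular momentum about an axis, and let $I'$ be $2\pi$ times the round norm. In either case set
\[
\Sigma_\alpha=\{I'+\alpha I=1\}.
\]
This is an ellipsoid, or the unit cosphere bundle of Katok's integrable Finsler metric. It has two closed Reeb orbits.

Away from these orbits there are angles $\theta,t\in\T$ in which the Liouville form is $I\,d\theta+I'dt$. Write $I=c_0+c_1y$, with $c_1>0$ and $y$ ranging over $(0,1)$ on $\Sigma_\alpha$. These are polar coordinates near the two orbits. In particular, each derivative of the change to or from ambient coordinates is bounded by a power of $1/(y(1-y))$.
\end{paragr}

\begin{paragr}\textbf{Lifts.}
Let $\A=\T\times(0,1)$, $R_\beta(\theta,y)=(\theta+\beta,y)$ and $R=R_\alpha$. A Hamiltonian $K$ generates the motion $\dot\theta=K_y$, $\dot y=-K_\theta$. Let $\G$ be the group of time-one maps of compactly supported Hamiltonians on $\A$.

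Our maps come with Hamiltonians. We say that $P$ is supported in a set when its Hamiltonian is, and $\|P\|_r$ denotes the $C^r$ norm of that Hamiltonian in time and space.

With $\lambda=(c_0+c_1y)\,d\theta$, the \textbf{action} of $g\in\G$ is the unique compactly supported function $a_g$ with $da_g=g^*\lambda-\lambda$. It is the following integral along trajectories:
\begin{equation}\label{E:action}
a_g=\int_0^1\big((c_0+c_1y)K_y-c_1K\big)\,dt.
\end{equation}
On $\A\times\R$ put $\hat g(z,s)=(gz,s-a_g(z))$ and $\hat R(z,s)=(Rz,s-1)$. These maps preserve $ds+\lambda$, and lifting respects composition and conjugation by $R$.

The \textbf{linear model} is $X=(\A\times\R)/\hat R$, with its flat metric, its Lebesgue probability measure $\mu$, and the flow $S_t$ that adds $t$ to $s$. For $H\in\G$, let $\Omega_H(w)\in X$ be the class of $\hat H^{-1}w$. Suppose that $HRH^{-1}=PR$ and $a_P>-1$. Then $\Omega_H$ is an isomorphism from the special flow over $PR$ under $1+a_P\circ R$ to $(X,S_t)$.
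\end{paragr}

\begin{paragr}\textbf{Suspension.}
\begin{proposition}\label{P:susp}
There is a constant $C_0$ with the following property. For $i\ge0$ let $P_i\in\G$ be supported in $\T\times[\epsilon_i,1-\epsilon_i]$. Assume that each $f_i=P_i\cdots P_0R$ is conjugate to $R$ by an element of $\G$, and that
\[
\eta(C,r)=\sum_i(2^i/\epsilon_i)^C\|P_i\|_r<\infty\quad\text{for all $C$ and $r$.}
\]
If $\eta(C_0,2)$ is small, there is a smooth hypersurface within $O(\eta(C_0,2))$ of $\Sigma_\alpha$ in $C^2$ that has exactly two closed Reeb orbits. On their complement, its Reeb flow with Liouville measure is the special flow over $f=\lim f_i$ under $\lim(1+a_{P_i\cdots P_0}\circ R)$.
\end{proposition}
\begin{proof}
Run the Hamiltonians one after another in time intervals of length $2^{-i-2}$ inside $(0,1)$. The result $K'$ is smooth and vanishes to infinite order at $y=0,1$. Put $K(t,z)=K'(t,R_{\alpha(1-t)}z)$, so that $\alpha y+K$ has time-one map $f$.

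Deform $\Sigma_\alpha$ by subtracting $c_1K$ from $I'$. By the bounds on the coordinates, this deformation extends smoothly over the two orbits, leaves them closed, and has $C^2$ size $O(\eta(C_0,2))$ for suitable $C_0$. The other characteristics are the trajectories of $\alpha y+K$. On the velocity of such a trajectory the Liouville form equals $1+(c_0+c_1y)K_y-c_1K$, so \eqref{E:action} gives the return time.

It remains to show that $f$ has no periodic point. We use Franks' lemma \cite[Proposition 1.3]{Fr88}. It states that an orientation-preserving homeomorphism $F$ of the plane has a fixed point if there are open discs $D_0,\dots,D_l=D_0$, pairwise equal or disjoint, such that $F(D_j)\cap D_j=\emptyset$ and some positive iterate of each $D_j$ meets $D_{j+1}$.

Lift to $\R\times(0,1)$ and suppose that $f^p(z)=z+(k,0)$, say with $k/p<\alpha$; the other case is symmetric. Choose a rational $u/v\in(k/p,\alpha)$. Put $F=f^v-(u,0)$ and $F_i=f_i^v-(u,0)$. Then $F^p(z)=z-(N,0)$ with $N>0$.

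For a small disc $D\ni z$ and large $i$, the disc $F_i(D)$ misses $D$, while $F_i^p(D)$ meets $D-(N,0)$. Since $F_i$ is conjugate to translation by $v\alpha-u>0$, some positive iterate of $D$ meets $D+(N',0)$ for an integer $N'>0$. Making the first transition $N'$ times and the second $N$ times gives a closed chain. So $F_i$ has a fixed point, a contradiction.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Scales.}
Let $q_k$ be the continued fraction denominators of $\alpha$. Call $\alpha$ \textbf{admissible} when $q_k^{2^k}\le q_{k+1}\le q_k^{2^{k+1}}$ for all large $k$. Such numbers are dense, and we fix one.

Any $q_k$ consecutive multiples of $\alpha$ meet every interval of length $2/q_k$ in $\T$. An open interval of length $\|q_{k-1}\alpha\|\in(1/(2q_k),1/q_k)$ has $q_k$ disjoint consecutive translates, which leave measure at most $q_{k-1}/q_{k+1}$ uncovered. Put
\[
Q_n=q_{4n},\qquad J_n=[n^{-2},1-n^{-2}].
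\]
For large $n$ we have $2^{n^2}\le\log Q_n\le2^{O(n^2)}$ and $\log Q_{n+22}\le2^{O(n)}\log Q_n$.

From now on $n$ is large. A bound on a $C^r$ norm is asserted for each fixed $r$ and all $n\ge n(r)$. These thresholds and all implicit constants are independent of the choices made in the construction.

A function or map depending on $n$ is \textbf{$q$-moderate} when, for each $r$, its $C^r$ norm is at most $q^{p_r(n)}$ for some polynomial $p_r$. For $k\ge n$, every $q_k$-moderate norm is at most $q_{k+1}^{1/10}$.

\textbf{Coordinates of direction $e$}, for an integer $e$ with $|e|\le n^6$, are
\[
x=\theta-ey,\qquad y,\qquad s_e=s+e(c_0y+c_1y^2/2).
\]
In these coordinates the contact form, the map $\hat R$ and formula \eqref{E:action} keep their form. Changing direction multiplies $C^r$ norms by at most a power of $n$.
\end{paragr}

\section{Shears}

\begin{paragr}\textbf{Basic Notions.}
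Let $\psi_\infty$ be the triangle wave given by $\psi_\infty(\xi)=\xi$ for $|\xi|\le\frac14$ and $\psi_\infty(\xi+\frac12)=-\psi_\infty(\xi)$. Let $\psi_n$ be its convolution with a fixed even mollifier scaled to radius $n^{-3}$.

A \textbf{shear} of direction $e$, amplitude $a$, frequency $\nu$, phase $\vartheta$ and profile $\psi$ is the map
\[
V(x,y)=(x,\ y+a\psi(\nu x+\vartheta)),
\]
where $x$ is a local real coordinate of direction $e$. Our profiles are always among the $\psi_n$, so $V^{-1}$ differs from $V$ only in its phase.

A \textbf{$V$-word} is a product of \textbf{letters}, each of the form $P$ or $VPV^{-1}$ with $P\in\G$. We call the maps $P$ the \textbf{entries} of the word. Having chosen a center, we write $\Pi(w,a)$ for the box around it with half-sides $10w$ in $x$ and $10a$ in $y$.
\end{paragr}

\begin{paragr}\textbf{Multiplying the Frequency.}
\begin{lemma}\label{L:mult}
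Let $c=10^{-5}$, and let $V$ have amplitude $a$, frequency $\nu$ and profile $\psi\in\{\psi_n,\psi_{n+1}\}$. Let $w\le a\le1$, $\nu w\ge1/c$ and $0<a'\le ca$, and let $m\ge n^4$ be an integer. There is a $V$-word of length at most $1/c$ that agrees on $\Pi(cw,ca)$ with a shear of amplitude $a'$, frequency $m\nu$ and profile $\psi_{n+1}$. Its entries are supported in $\Pi(w,a)$ and satisfy $\|P\|_r\le C_r(a/\nu)(m^2/w)^r$ in the coordinates $(x,y)$.
\end{lemma}
\begin{proof}
Put the center at the origin and set $\xi=\nu x+\vartheta$ and $\eta=y/a$. Then $V(\xi,\eta)=(\xi,\eta+\psi(\xi))$. We first work with the maps $L_\phi(\xi,\eta)=(\xi+\phi(\eta),\eta)$ and cut them off afterwards. Put $\delta=10^{-3}$ and $\sigma=1/(2m)\le\delta$.

Let $\phi$ be supported in $[-\delta,\delta]$ with $|\phi|\le\delta$. Let $\phi^\sharp$ be its $1$-periodization and put $\check\phi(\eta)=\phi(-\eta)$. Define
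\[
F=L_{\id}^{-1}\,(VL_{\check\phi}V^{-1})\,L_{\id}.
\]
Suppose that $|\eta|\le5\delta$. Since $\psi(\xi)=\xi$ on $[-\frac15,\frac15]$, substitution gives
\[
F(\xi,\eta)=(\xi,\eta+\phi^\sharp(\xi))\quad\text{if }d(\xi,\Z)\le\tfrac1{10}.
\]
In general $F$ moves a point only if $|\eta-\psi(\xi+\eta)|\le\delta$. So it fixes our point if $d(\xi,\frac12\Z)\ge12\delta$. It always changes $\xi$ by at most $2\delta$ and $\eta$ by at most $\delta$.

Next let $0\le\chi\le1$ equal $1$ on $[-\frac3{16},-\frac1{16}]$ and vanish outside $[-\frac14,-\frac1{32}]$. Define
\[
G=L_{1/8}^{-1}\,(VL_{\sigma\chi}V^{-1})\,L_{1/8}.
\]
This map changes each coordinate by at most $\sigma$. For $|\eta|\le5\delta$, it is translation by $(\sigma,\sigma)$ where $d(\xi,\Z)\le20\delta$, and it is the identity where $d(\xi,\Z+\frac12)\le20\delta$.

It follows that for $|\eta|\le2\delta$ and all $\xi$,
\begin{equation}\label{E:comm}
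FGF^{-1}G^{-1}(\xi,\eta)=\big(\xi,\ \eta+\phi^\sharp(\xi)-\phi^\sharp(\xi-\sigma)\big).
\end{equation}
Indeed, within $14\delta$ of $\Z$ the two explicit formulas apply. Within $14\delta$ of $\Z+\frac12$ both factors $G^{\pm1}$ act trivially. Everywhere else both factors $F^{\pm1}$ act trivially.

Conjugating by $L_{j\delta}$ gives \eqref{E:comm} for $\phi$ supported in $[(j-1)\delta,(j+1)\delta]$. Use a fixed partition of unity to split $\frac{a'}{2a}\psi_{n+1}(m\xi)$ into $1000$ such functions $\phi^\sharp$, and multiply the corresponding commutators. Points with $|\eta|\le10c$ stay in $|\eta|\le2\delta$ under the partial products. Their total displacement in $\eta$ is
\[
\frac{a'}{2a}\Big(\psi_{n+1}(m\xi)-\psi_{n+1}(m\xi-\tfrac12)\Big)=\frac{a'}{a}\psi_{n+1}(m\xi).
\]

We have used $14000$ letters, and each $L_\phi$ was applied only where $|\eta|\le1$. Replace $L_\phi$ by the time-one map of $(a/\nu)\chi_0(x/w)\Phi(y/a)$. Here $\Phi'=\phi$ on $[-2,2]$, $\chi_0=1$ on $[-5,5]$, and both $\Phi$ and $\chi_0$ are supported in $(-10,10)$. The total horizontal displacement is at most $28000/\nu\le w$, so the word is unchanged on $\Pi(cw,ca)$. Finally $\|\Phi\|_{C^r}\le C_rm^{2r}$, which gives the bound on the entries.
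\end{proof}

\begin{lemma}\label{L:iter}
Let $w=1/(100Q_n)\le a\le1$. Let $V$ have profile $\psi_n$, amplitude $a$ and frequency $\nu$, where $\kappa=\nu w\ge Q_n^{1/5}$. There is a $V$-word of length $e^{O(n^3)}$ with the following property. On the $(\theta,y)$-square of radius $Q_n^{-2}$ about the center, it agrees with a shear of profile $\psi_{n+1}$, frequency at least $Q_{n+22}$, and any prescribed amplitude at most $Q_n^{-2}$. Its entries are supported in $\Pi(w,a)$, and for $r\ge2$ they satisfy
\[
\|P\|_r\le C_r\,(a/w)\,Q_n^{2r-4}\,\kappa^{-1/2}.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L:mult} $n^3$ times, with $w_i=c^iw$, $a_i=c^ia$, $\kappa_i=\nu_iw_i$ and $m_i=\lfloor\kappa_i^{1/n}\rfloor$. Use the prescribed amplitude in the last round.

If a $V$-word $G_i$ agrees with the shear $V_i$ on $\Pi(w_i,a_i)$, then $V_iPV_i^{-1}=G_iPG_i^{-1}$ for $P$ supported in that box. So each round multiplies the length by at most $3/c$.

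We have $\kappa_{i+1}=cm_i\kappa_i\ge\kappa_i^{1+1/(2n)}$. Hence the final frequency has logarithm at least $e^{n^2/3}\log\kappa\ge\log Q_{n+22}$. The entries introduced in round $i$ have norm at most $C_r(a/w)w_i^{2-r}\kappa_i^{2r/n-1}$. Since $w_i\ge Q_n^{-3/2}$ throughout, the stated bound holds and the last box contains the square.
\end{proof}
\end{paragr}

\section{Moves}

\begin{paragr}\textbf{Conjugating Along a Tower.}
\begin{lemma}\label{L:tower}
Let $U,RU,\dots,R^{q-1}U$ be disjoint open sets. Let $g_0,\dots,g_{q-1}\in\G$ be supported in $U$, with $R^qg_{q-1}R^{-q}=g_0$. Put $h=\prod_jR^jg_jR^{-j}$. Then for every $H\in\G$,
\[
(Hh)R(Hh)^{-1}=P\,HRH^{-1},\qquad P=\prod_{j=1}^{q-1}(HR^j)\,g_jg_{j-1}^{-1}\,(HR^j)^{-1},
\]
and the factors of $P$ have disjoint supports.
\end{lemma}
\begin{proof}
The map $RhR^{-1}$ equals $g_0$ on $U$ and equals $R^jg_{j-1}R^{-j}$ on $R^jU$ for $1\le j<q$. Now use $hRh^{-1}=h(RhR^{-1})^{-1}R$.
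\end{proof}
We say that $g_jg_{j-1}^{-1}$ is \textbf{inserted at level $j$}. Because the supports are disjoint, $\|P\|_r$ is the largest norm of a factor. The norm of a factor involves $H$ only on the set where the insertion is made.
\end{paragr}

\begin{paragr}\textbf{Ready Conjugacies.}
\begin{definition}
A map $H\in\G$ is \textbf{\emph{$n$-ready in direction $e$}} when it is supported in $\T\times J_{3n+2}$, satisfies $|a_H|\le Q_n$, and has the following two properties.
\begin{enumerate}
\item[(R1)] For every $y\in(0,1)$ there is a square of radius $Q_n^{-2}$, centered at height $y$, on whose intersection with $\A$ the map $H$ is affine.
\item[(R2)] On some square of radius $Q_n^{-2}$ centered at height $\frac12$ we have $H=\Psi V^{-1}$. Here $\Psi$ is affine, and $V$ is a shear of direction $e$, profile $\psi_{n+1}$, frequency at least $Q_{n+22}$ and amplitude $(n+1)^{-4}q_{4n+2}^{-3}$.
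\end{enumerate}
The linear parts of these affine maps are required to have norm at most $Q_n$.
\end{definition}

\begin{lemma}\label{L:start}
There is a map $H$ that is $n$-ready in direction $0$ such that $HRH^{-1}=PR$, where $P$ is supported in $\T\times[\frac14,\frac34]$ and $\|P\|_2=O(Q_n^{-1/10})$.
\end{lemma}
\begin{proof}
Let $U=B\times(0,1)$, where $B$ has length $\|q_{4n-1}\alpha\|$. Use Lemma~\ref{L:iter} at the center of $U$ with $a=w$ and $\kappa=Q_n^{1/5}$. The entries have $C^2$ norm $O(Q_n^{-1/10})$.

The shear $V$ has a periodic Hamiltonian of size $O(a/\nu)$. Cut it off at scale $w$ to obtain a map supported in $U$ that equals $V$ on $\Pi(w,w)$ and has $C^2$ norm $O(\kappa)$. This map is the $\lceil Q_n^{1/2}\rceil$-th power of a map of $C^2$ norm $O(Q_n^{-3/10})$. So the word is a product of fewer than $Q_n/4$ maps of $C^2$ norm $O(Q_n^{-1/10})$.

In the tower of height $Q_n$ over $U$, start from $g_0=\id$. Insert these maps at consecutive levels, and then insert their inverses in reverse order. Let $H$ be the resulting map $h$. Level $0$ gives (R1), and the level carrying the complete word gives (R2). The bound on the action follows from \eqref{E:action}.
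\end{proof}

The next lemma stretches the squares into thin strips of almost full height, in a direction of our choice.

\begin{lemma}\label{L:strips}
Let $H$ be $(n-1)$-ready in direction $e'$. Let $e$ be any direction and put $q=q_{4n-2}$. There is $h'\in\G$, supported in a subset of $\T\times J_{3n+2}$ of area at most $4/q$, such that $H'=Hh'$ satisfies
\[
H'RH'^{-1}=P'HRH^{-1},\qquad\|P'\|_r\le Q_{n-1}^{-1},\qquad|a_{H'}|\le q_{4n-1}.
\]
Moreover, there are intervals $W_0,W_1,W_2$ of length $2q^{-6}$ such that, in coordinates of direction $e$,
\begin{enumerate}
\item[(0)] $h'$ is the identity on $W_0\times(0,1)$;
\item[(1)] $H'$ is affine on $W_1\times J_{3n+1}$; and
\item[(2)] $H'=\Psi V^{-1}$ on $W_2\times J_{3n+1}$, where $\Psi$ is affine and $V$ is a shear of direction $e$, profile $\psi_n$, amplitude $n^{-4}$ and frequency at least $Q_{n+21}$.
\end{enumerate}
The linear parts of the affine maps have norm at most $Q_n$.
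\end{lemma}
\begin{proof}
Put $u=q^{-2}$, $U=\{|x|<2u\}$, $\bar y=y-\frac12$ and $\sigma=e'-e$. Flow for time $3\log q$ with the Hamiltonian $x\bar y$, cut off between $[-\frac u2,\frac u2]\times J_{3n+1}$ and $[-u,u]\times J_{3n+2}$. Then flow for time $1$ with $\sigma\bar y^2/2$, cut off between the boxes of radii $u/2$ and $u$ about $(0,\frac12)$. Call the composition $g$.

Use the coordinates $(x/u,y)$ for the first flow and $(x/u,\bar y/u)$ for the second. In them, each $C^r$ norm of the vector field is polynomial in $n$. By Gronwall's inequality, $g^{\pm1}$ are $q$-moderate.

Let $W=[-q^{-6},q^{-6}]$. On $W\times J_{3n+1}$ the map $g$ is affine. It sends $(x,y)$ to the point whose coordinates of direction $e'$ are
\begin{equation}\label{E:affine}
\big(q^3x-\sigma/2,\ \tfrac12+q^{-3}\bar y\big).
\end{equation}

Write $R^q=R_\beta$ with $|\beta|<1/q_{4n-1}$. The isotopy $R_{-t\beta}\,g\,R_{t\beta}\,g^{-1}$ has the Hamiltonian
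\[
k_t=\beta\,(y\circ g^{-1}\circ R_{t\beta}-y).
\]
This is $\beta$ times a $q$-moderate function, and it is supported in $|x|\le u+|\beta|$.

Put $M=100n^6Q_{n-1}^2$. For $0\le i\le M$ let $\chi_i(y)$ be a standard cutoff, equal to $1$ for $y\le(i-1)/M$ and to $0$ for $y\ge i/M$. Let $\ell_i$ be the time-one map of $\chi_ik_t$. Then $\ell_0=\id$ and $\ell_Mg=R^{-q}gR^q$.

These isotopies move points by much less than $1/M$. Hence $\ell_i\ell_{i-1}^{-1}$ is supported in $U\cap\{|y-i/M|\le4/M\}$, and its Hamiltonian is again $\beta$ times a $q$-moderate function. This support has diameter less than $Q_{n-1}^{-2}/4$. So among any $q_{4n-3}$ consecutive powers of $R$, one carries it into a square given by (R1).

Apply Lemma~\ref{L:tower} with height $q$, starting from $g_0=g$. Insert nothing in the first $q_{4n-3}$ levels. Among these are levels $j_1$ and $j_2$ at which $R^jg(W\times J_{3n+1})$ lies in a square of type (R1) and of type (R2), respectively. Afterwards insert the maps $\ell_i\ell_{i-1}^{-1}$ in order, each inside a square of type (R1). This needs at most $(M+1)q_{4n-3}<q$ levels, and it ends with $g_{q-1}=R^{-q}gR^q$, as required.

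Let $h'$ be the resulting map. Each factor of $P'$ is an affine conjugate of an inserted map, so $\|P'\|_r\le q_{4n-1}^{-1/2}$. The action of $h'$ is $q$-moderate, which gives the bound on $a_{H'}$. Finally take $W_0=W+3u/2$ and $W_i=W+j_i\alpha$ for $i=1,2$. Statements (1) and (2) follow from \eqref{E:affine}.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Permuting Heights.}
Fix a direction $e$ and an interval $B$ of length $\|q_{4n-1}\alpha\|$. Let $b=b_n$ be the largest power of two not exceeding $1/Q_{n+20}$. A \textbf{cell} is one of the $1/b$ equal subintervals of $(0,1)$. Pack intervals $B_c$ of length $b$ into $B$, keeping distance $4b$ from its ends.

In coordinates of direction $e$, the \textbf{columns} $B_c\times(0,1)\times[0,Q_n)$ embed disjointly in $X$. They cover all but $O(1/Q_n)$ of it.

\begin{definition}
An \textbf{\emph{$n$-move in direction $e$}} is a map of $X$ that is the identity off the columns and has the form $(x,y,s_e)\mapsto(x,\pi_cy,s_e)$ on column $c$. Here each $\pi_c$ permutes the cells by translations.
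\end{definition}

\begin{lemma}\label{L:sort}
Let $V$ be a shear of direction $e$, profile $\psi_n$, amplitude $a=n^{-4}$, phase $0$ and frequency $\nu\ge Q_{n+21}$. For any permutations $\pi_c$ there is a $V$-word $g$ of length $2^{O(n^2)}$ such that $g(x,y)=(x,\pi_cy)$ on all but a proportion $O(n^{-2})$ of each $B_c\times(0,1)$. Its entries are supported in $B\times J_{3n}$, at distance at least $b$ from the sides. Their Hamiltonians are $\nu^{-1}$ times $Q_{n+20}$-moderate functions.
\end{lemma}
\begin{proof}
After changing $\pi_c$ on a proportion $O(n^{-2})$ of the cells, we may assume that it moves only cells contained in $J_n$.

Batcher's merge exchange \cite[\S5.2.2, Algorithm M]{Kn98} sorts any list of $l$ items in $O(\log^2l)$ passes. Each pass compares disjoint pairs whose positions differ by a common amount, which does not depend on the list. It therefore suffices to carry out one pass. That is, given a multiple $d$ of $b$, we must exchange a union of cells $Y_c\subset J_n$ with the disjoint set $Y_c+d\subset J_n$, simultaneously for all $c$.

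Put $\xi=\nu x$. Call a point \emph{good} when
\[
d(x,\partial B_c)\ge bn^{-2},\qquad d(y,\tfrac b2\Z)\ge bn^{-2},\qquad d(\xi,\tfrac14+\tfrac12\Z)\ge3n^{-3}.
\]
All but a proportion $O(n^{-2})$ of the points are good, and a pass preserves goodness. We realize the pass exactly on good points.

Put $N=n^7$ and $\sigma=d/(2Na)\le n^{-3}$. Let $P$ be translation by $\sigma/\nu$ in $x$, cut off outside the heights $J_{2n}$ and near the sides of $B$. Where the cutoffs are not met, $(VPV^{-1}P^{-1})^N$ equals
\[
F(x,y)=\big(x,\ y+Na(\psi_n(\xi)-\psi_n(\xi-\sigma))\big).
\]
The map $F$ changes $y$ by at most $d/2$. So the word and its inverse equal $F^{\pm1}$ on each $B_c\times(Y_c+d/2)$. For good $\xi$, the change in $y$ is $\varepsilon(\xi)d/2$, where $\varepsilon=\pm1$ and $\varepsilon(\xi\pm\frac12)=-\varepsilon(\xi)$.

Choose a $b$-periodic function $\Phi$ that vanishes near $b\Z$ and has $\Phi'=\pm\frac12$ at good heights. Choose cutoffs $\chi_c$ supported in $B_c$ and equal to $1$ at distance at least $bn^{-2}/2$ from its ends. Let $P_Y$ be generated by the function equal to $\nu^{-1}\chi_c(x)\Phi(y)$ on each $B_c\times Y_c$ and to zero elsewhere. Let $P^+$ be $P_Y$ translated upward by $d/2$. By the preceding paragraph, $FP^+F^{-1}$ and $F^{-1}P^+F$ are $V$-words of length $O(N)$.

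The first of these moves a good point exactly when $\varepsilon=-1$ and $y\in Y_c$, or $\varepsilon=1$ and $y\in Y_c+d$. It sends such a point to $(\xi+\Phi'(y),\,y-\varepsilon d)$, which is again of one of these two types. The second word does the same with the signs reversed. Their product therefore exchanges $Y_c$ with $Y_c+d$ and adds $\Phi'(y)$ to $\xi$ there. Composing with $P_{Y\cup(Y+d)}^{-1}$ restores $\xi$.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Realizing a Move.}
\begin{theorem}\label{T:move}
Let $H$ be $(n-1)$-ready and let $M$ be an $n$-move in direction $e$. There is a map $H_*$, $n$-ready in direction $e$, such that:
\begin{enumerate}
\item[(i)] $H_*RH_*^{-1}=P''P'HRH^{-1}$, where $P'$ and $P''$ are supported in $\T\times J_{3n+2}$ and have $C^r$ norm at most $Q_{n-1}^{-1}$; and
\item[(ii)] for all $w\in\A\times[0,2]$ outside a set of measure $O(n^{-2})$, we have $\Omega_H(w)=S_\tau M\,\Omega_{H_*}(w)$ for some $|\tau|\le b_n$.
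\end{enumerate}
\end{theorem}
\begin{proof}
Take $H'$ and $P'$ from Lemma~\ref{L:strips}. We apply Lemma~\ref{L:tower} to $H'$, with $U=B\times(0,1)$ and height $Q_n$. Put $q'=q_{4n-1}$. Among any $q'$ consecutive levels, some level lies over each of $W_0$, $W_1$ and $W_2$.

Let $V$ be the shear of Lemma~\ref{L:strips}(2), transferred to $U$ and given phase $0$. Let $g$ be the word of Lemma~\ref{L:sort} for $M$. Let $G$ be the word of Lemma~\ref{L:iter} at the center of $U$, with the amplitude required in (R2). Both words have length $e^{O(n^3)}$. Since $\nu\ge Q_{n+21}$, their entries satisfy $\|P\|_r\le Q_{n+21}^{-1/5}$.

We insert a letter $P$ at a level over $W_1$, where it contributes an affine conjugate of $P$.

For a letter $VPV^{-1}$, first choose three levels in increasing order, over $W_1$, $W_2$ and $W_1$. At the middle level, $H'R^j=\Psi V_\vartheta^{-1}$, where $\Psi$ is affine and $V_\vartheta$ is $V$ with some phase $\vartheta\in[0,1)$. If $L$ is translation by $\vartheta/\nu$ in $x$, then
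\[
VPV^{-1}=L\,\big(V_\vartheta(L^{-1}PL)V_\vartheta^{-1}\big)\,L^{-1}.
\]
Cut off the two outer translations within $B\times J_{3n+1}$, away from the support of the middle factor. The identity remains true, and we insert the three factors at the three levels. The middle one contributes the affine conjugate $\Psi L^{-1}PL\Psi^{-1}$. Every contribution thus has norm at most $Q_{n+21}^{-1/5}$ times a $Q_n$-moderate quantity.

Now proceed in the following order, where removing a word means inserting its inverse.
\begin{enumerate}
\item[(a)] Keep $g_j=\id$ for the first $q'$ levels.
\item[(b)] Insert $G$, keep it for $q'$ levels, and remove it.
\item[(c)] Insert $g$, keep it until level $Q_n-q'^2$, and remove it.
\end{enumerate}
Each word takes at most $e^{O(n^3)}q'$ levels to insert. So $g_{Q_n-1}=\id$, and $g_j=g$ for $q'^2\le j\le Q_n-q'^2$. Let $h''$ be the resulting map and put $H_*=H'h''$. Then (i) holds.

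The derivative $K_y$ at fixed $x$ has the same supremum for $K$ and for $K\circ V^{-1}$. By \eqref{E:action} in direction $e$, each inserted map therefore changes $s_e$ by $O(Q_{n+21}^{-1/5})$. So each $\hat g_j$ changes $s_e$ by at most $b_n$. In particular $|a_{H_*}|\le2q'$.

A level over $W_1$ from (a) gives (R1) at heights in $J_{3n}$. A level over $W_0$ from (a) gives it at all other heights, since $H$ is the identity outside $\T\times J_{3n-1}$. A level over $W_1$ at which $g_j=G$ gives (R2). Hence $H_*$ is $n$-ready.

For (ii), write $p=\hat H_*^{-1}w=(z,s)$, so that $|s_e|\le3q'$. As $H_*$ preserves area, outside a set of measure $O(n^{-2})$ the following hold:
\begin{itemize}
\item $z\in R^jU$ with $q'^2\le j\le Q_n-q'^2$;
\item the formula of Lemma~\ref{L:sort} is valid at $R^{-j}z$; and
\item $h''z$ lies outside the support of $h'$.
\end{itemize}
Then $\hat R^{-j}p$ lies in a column, and $\hat H^{-1}w=\hat h'\hat h''p=\hat R^j\hat g\hat R^{-j}p$. Passing to $X$ gives (ii).
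\end{proof}
\end{paragr}

\section{Approximation Theorems}

\begin{paragr}\textbf{Approximate Conjugacies.}
\begin{theorem}\label{T:approx}
Let $(Z,\zeta_t)$ be a polynomial flow. There is a constant $C$ such that, for every large denominator $L=q_k$, there is an isomorphism of measure spaces $\Phi:X\to Z$ with the following properties.
\begin{enumerate}
\item[(i)] For each $\tau\ge1$, outside a set of measure $C\tau/L$ we have $\Phi S_t=\zeta_t\Phi$ for all $|t|\le\tau$.
\item[(ii)] For each $\delta\le1/L$, both $\Phi$ and $\Phi^{-1}$ are $(\delta^C,\delta,C/L)$-continuous.
\end{enumerate}
\end{theorem}
\begin{proof}
We build a Rokhlin tower in $Z$ by the usual greedy choice of markers. Put $K=L^2$. By (P2), we can divide $[0,1)$ into $l=L^{O(1)}$ equal intervals $I_i$ so that the sets
\[
I_i^*=I_i\setminus\bigcup_{j=1}^KT^{-j}I_i
\]
cover all but a set $E$ of measure at most $L^{-3}$. Define
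\[
A_i=I_i^*\setminus\bigcup_{i'<i}\ \bigcup_{|j|\le K}T^jA_{i'},\qquad A=\bigcup_iA_i.
\]
Visits to $A$ are more than $K$ steps apart. Every point outside $T^KE$ has visited $A$ within the last $2K$ steps. Whether $z\in A$ is determined by the intervals that contain $T^jz$ for $|j|\le(l+1)K$.

From each $(z,0)$ with $z\in A$, follow the flow until the next visit to $A$, but for at most $2K+1$ returns to the base. These segments are disjoint, have length comparable to $L^2$, and cover all but $O(L^{-3})$ of $Z$. Cut them into pieces of length $L$ and discard the remainders. Label the $i$th piece over $z$ by $z+i$. Up to measure $O(1/L)$, this presents $Z$ as a tower $B_Z\times[0,L)$ with $B_Z\subset[0,O(L)]$.

Up to measure $1/L$, the space $X$ is a tower of height $L$ over a rectangle of width $\|q_{k-1}\alpha\|$ and height $1$. Identify the rectangle with an interval using $\iota$ and scaling. Map this interval to $B_Z$ in an increasing, measure-preserving way until one of the two is exhausted. Extend along the flows, and match the two remainders arbitrarily. This defines $\Phi$, and (i) is immediate.

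For (ii), note that on the towers $\Phi^{\pm1}$ are compositions of the following maps. Each is $(\delta^{O(1)},\delta,O(1/L))$-continuous for all $\delta\le1/L$.
\begin{itemize}
\item The passage between $X$ and its tower coordinates. Exclude a thin neighborhood of the boundary of the tower.
\item The scaled maps $\iota^{\pm1}$.
\item The increasing map and its inverse. The inverse is Lipschitz. The map itself oscillates by more than $\delta/2$ on at most $O(L/\delta)$ intervals of any grid, and we exclude these intervals for a fine grid.
\item The passage between $Z$ and its tower coordinates. Apply (P1) to the $L^{O(1)}$ iterates involved. Exclude points whose orbit segments pass very near an endpoint of some $I_i$, and points very near the floor, the roof or a cut. Two remaining nearby points have the same markers, and their base points and sums of $\varrho$ are close.\qedhere
\end{itemize}
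\end{proof}
\end{paragr}

\begin{paragr}\textbf{Products of Five Moves.}
For large $m$ put $\delta_m=Q_{5m+20}^{-10}$.

\begin{theorem}\label{T:five}
Fix $C\ge1$ and let $n=5m$ be large. Let $\Theta$ be a $(\delta_m^C,\delta_m,m^{-2})$-continuous automorphism of $(X,\mu)$. Suppose that, outside a set of measure $m^{-2}$, we have $\Theta S_t=S_t\Theta$ for all $|t|\le Q_{n+3}$. Then there are $j$-moves $M_j$, for $n<j\le n+5$, such that $M_{n+1}\cdots M_{n+5}$ is within $4\delta_m$ of $\Theta$ outside a set of measure $O(m^{-2})$.
\end{theorem}
\begin{proof}
Two moves will spread every vertical line evenly over $X$, after which one vertical move suffices. Write $\delta=\delta_m$ and $E=m^6$. Let $N$ be a power of two between $\delta^{-C-1}$ and $2\delta^{-C-1}$, and expand $y$ in base $N$.

Let $D_E$ exchange the first two digits of $y$, keeping the other two coordinates of direction $E$ fixed. Let $D_0$ exchange the first and third digits, keeping $u=(\theta,s)$ fixed. Both maps are involutions of $X$ that commute with the flow. Put $\Lambda=D_0D_E$ and $\gamma(y)=(y,-c_0y-c_1y^2/2)$.

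Fix $u$, and let the first three digits of $y$ be independent and uniform. Then $\Lambda(u,y)$ is within $O(E/N)$ of
\begin{equation}\label{E:spread}
\big(u+E(\gamma(Y_2)-\gamma(Y_1)),\ Y_3\big),
\end{equation}
where $Y_1,Y_2,Y_3$ are independent and uniform in $(0,1)$.

The vector $v=\gamma(Y_2)-\gamma(Y_1)$ has density $1/(c_1|v_1|)$ on a region bounded by parabolic arcs. Translation by a small vector $h$ changes this density by $O(|h|^{1/2})$ in $L^1$. Indeed, the part with $|v_1|\le|h|^{1/2}$ has mass $O(|h|^{1/2})$, and the rest has variation $O(|h|^{-1/2})$.

So bounded translations change the law of $Ev$ by $O(E^{-1/2})$. Averaging over a fundamental domain of the torus shows that the law of \eqref{E:spread} is within $O(m^{-3})$ of $\mu$ in total variation. Hence $\Lambda(u,y)$ can be coupled to a $\mu$-distributed point at distance at most $\delta^C$, with probability $1-O(m^{-3})$.

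Consider the columns of step $n+3$ in direction $0$. In column $c$ choose $(x_c,s_c)$ uniformly at random. In each cell $i$ choose $y_{c,i}$ uniformly at random, and put $p_{c,i}=(x_c,y_{c,i},s_c)$. Since $b_{n+3}\le N^{-4}$, the coupling above applies to the empirical measure of $(\Lambda p_{c,i})_i$.

Call a point exceptional if it lies in either of the two exceptional sets of $\Theta$. Let $\eta_c$ be the proportion of $i$ for which $\Lambda p_{c,i}$ is exceptional. Applying $\Theta$ couples the empirical measure of $(\Theta\Lambda p_{c,i})_i$ to $\mu$ within distance $\delta$, except with probability $\eta_c+O(m^{-2})$.

Glue the two couplings along $\mu$. The result is a doubly stochastic matrix, and hence an average of permutation matrices. So some permutation $\pi_c$ satisfies
\begin{equation}\label{E:match}
d(\Lambda p_{c,\pi_ci},\ \Theta\Lambda p_{c,i})\le2\delta
\end{equation}
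for all but a proportion $\eta_c+O(m^{-2})$ of the $i$. These permutations define $M_{n+3}$.

Let $p=(x,y,s)$ lie in column $c$ and cell $i$. Put $t=s-s_c$ and $p'=S_tp_{c,i}$. The map $\Lambda$ is $O(E)$-Lipschitz within a cell. So $\Lambda M_{n+3}p$ is within $\delta^C$ of $S_t\Lambda p_{c,\pi_ci}$, and $\Lambda p$ is within $\delta^C$ of $\Lambda p'$. If none of $\Lambda p$, $\Lambda p'$ and $\Lambda p_{c,i}$ is exceptional, then $\Theta\Lambda p$ is within $\delta$ of $\Theta\Lambda p'=S_t\Theta\Lambda p_{c,i}$. Since $S_t$ is an isometry, \eqref{E:match} then gives
\[
d(\Lambda M_{n+3}p,\ \Theta\Lambda p)\le4\delta.
\]

When $p$ is also chosen at random, each of $p$, $p'$ and $p_{c,i}$ is uniformly distributed on the columns. So for some choice of the $p_{c,i}$, this inequality fails only on a set of measure $O(m^{-2})$. Thus $D_0D_EM_{n+3}D_ED_0$ approximates $\Theta$ as required.

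Finally, replace the four outer factors by the moves that agree with them on the columns of their respective steps. This is possible because $b_{n+1}\le N^{-3}$, and it changes the product on a set of measure $O(1/Q_n)$.
\end{proof}
\end{paragr}

\section{Realization Theorem}

\begin{paragr}\textbf{Realizing Polynomial Flows.}
Geodesic and Reeb flows carry their normalized Liouville measures. Closed orbits are counted without their iterates.

\begin{theorem}\label{T:main}
Every polynomial flow is isomorphic to each of the following:
\begin{enumerate}
\item[(i)] the geodesic flow of a $C^\infty$ Finsler metric on $S^2$ with exactly two closed geodesics; and
\item[(ii)] the Reeb flow of a $C^\infty$ strictly convex hypersurface in $\R^4$ with exactly two closed orbits.
\end{enumerate}
For every admissible $\alpha$, the unit cosphere bundle in (i) and the hypersurface in (ii) can be taken arbitrarily $C^2$-close to $\Sigma_\alpha$. In particular they can be taken arbitrarily $C^2$-close to round.
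\end{theorem}
\begin{proof}
\emph{The hypersurface.} Let $\Phi_m$ be given by Theorem~\ref{T:approx} for $L_m=Q_{5m+6}$. The map $\Theta_m=\Phi_m^{-1}\Phi_{m+1}$ satisfies the hypotheses of Theorem~\ref{T:five}, with $C$ independent of $m$. Let $G_m=M_{5m+1}\cdots M_{5m+5}$ be the resulting product of moves.

Choose $n_0=5m_0$ large and take $H_{n_0}$ from Lemma~\ref{L:start}. For $n>n_0$, obtain $H_n$ from $H_{n-1}$ and $M_n$ by Theorem~\ref{T:move}. The successive perturbations satisfy the hypotheses of Proposition~\ref{P:susp}, and $\eta(C_0,2)\to0$ as $n_0\to\infty$.

We obtain a smooth hypersurface with two closed orbits, as close to $\Sigma_\alpha$ in $C^2$ as we wish. It is therefore strictly convex in case (ii). In case (i) it is fiberwise strictly convex, so its Reeb flow is a Finsler geodesic flow.

Let $(Y,\varphi_t)$ be the limiting special flow, and let $(Y_n,\varphi^n_t)$ be the special flow over $H_nRH_n^{-1}$. Both $Y$ and $Y_n$ are subsets of $\A\times[0,2]$, and they differ in measure $O(1/Q_n)$. Also $\varphi_t^n\to\varphi_t$ almost everywhere. The map $\Omega_n=\Omega_{H_n}$ is an isomorphism from $(Y_n,\varphi^n_t)$ to $(X,S_t)$.

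A move commutes with short time shifts except near the ends of its columns. So Theorem~\ref{T:move}(ii) gives, for $l>m$,
\begin{equation}\label{E:chain}
\Omega_{5m}(w)=S_\tau\,G_m\cdots G_{l-1}\,\Omega_{5l}(w)\quad\text{for some }|\tau|\le2b_{5m+1},
\end{equation}
outside a set of measure $O(\sum_{m\le j<l}j^{-2})$.

\emph{The factor map.} Put $\pi_m=\Phi_m\Omega_{5m}:Y\to Z$. By \eqref{E:chain} with $l=m+1$, the maps $\Omega_{5m}$ and $\Theta_m\Omega_{5m+5}$ are within $5\delta_m$ outside a set of measure $O(m^{-2})$. By Theorem~\ref{T:approx}(ii), $\pi_m$ and $\pi_{m+1}$ are then within $1/L_m$ outside a set of measure $O(m^{-2})$. So $\pi_m$ converges almost everywhere to a measure-preserving map $\pi:Y\to Z$.

We use the following consequence of Lusin's theorem. If maps converge in measure and their laws are bounded by a fixed finite measure, then their compositions with a fixed Borel map converge in measure.

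For fixed $t$, we have $\pi_m\varphi_t^{5m}=\zeta_t\pi_m$ outside a set of measure $o(1)$. Since $\varphi_t^{5m}$ preserves measure, we may replace $\pi_m$ by $\pi$ on the left with an error tending to zero in measure. Letting $m\to\infty$ gives $\pi\varphi_t=\zeta_t\pi$.

\emph{Injectivity.} For $l>m$, consider the measure-preserving maps
\[
\Gamma_{m,l}=G_m\cdots G_{l-1}\Phi_l^{-1}:Z\to X.
\]
An $n$-move is $n^{O(1)}$-Lipschitz on each box formed by a column and a cell. It is therefore $(\delta,\,n^{O(1)}\delta,\,n^{O(1)}\delta/b_n)$-continuous for every $\delta$. It follows that $G_m\cdots G_{l-1}$ is $(4\delta_l,\delta_l^{1/2},\delta_l^{1/2})$-continuous.

Now $\Gamma_{m,l+1}\Phi_{l+1}$ and $\Gamma_{m,l}\Phi_{l+1}$ are the compositions of this map with $G_l$ and with $\Theta_l$, respectively. So they are within $\delta_l^{1/2}$ outside a set of measure $O(l^{-2})$. Hence $\Gamma_{m,l}$ converges almost everywhere, as $l\to\infty$, to a map $\Gamma_m$.

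Relation \eqref{E:chain} says that $\Omega_{5m}=S_\tau\Gamma_{m,l}\pi_l$. Letting $l\to\infty$, we obtain
\[
\Omega_{5m}(w)=S_\tau\,\Gamma_m\pi(w)\quad\text{for some }|\tau|\le2b_{5m+1},
\]
outside a set of measure $O(1/m)$. Since $\Omega_{5m}$ conjugates the flows, the maps $(\Omega_{5m}|_{Y_{5m}})^{-1}\Gamma_m\pi$ converge in measure to the identity of $Y$. The identity is thus a measurable function of $\pi$, and $\pi$ is an isomorphism.

For the last assertion of the theorem, take admissible $\alpha$ near $0$ in case (i) and near $1$ in case (ii).
\end{proof}
\end{paragr}

\section{Specific Polynomial Flows}

\begin{paragr}\textbf{A Criterion for Smooth Flows.}
\begin{proposition}\label{P:smooth}
Let $\zeta_t$ be a smooth flow on a closed manifold, preserving a smooth volume. Suppose that for some $C$, all $z$ and all $|t|\ge1$,
\[
\|D\zeta_t\|\le C|t|^C\qquad\text{and}\qquad d(\zeta_tz,z)\ge C^{-1}|t|^{-C}.
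\]
Then $\zeta_t$ is polynomial.
\end{proposition}
\begin{proof}
The flow has no fixed points and no closed orbits. Choose finitely many transversals whose interiors meet every orbit in bounded time, each being a cube in coordinates in which the flux measure is Lebesgue measure. By subdividing them and sliding the pieces along the flow, we may take them disjoint. Let $T$ be the return map and $\varrho$ the return time.

Outside a set of measure $O(N\delta)$, an orbit stays at distance $\delta$ from the boundaries of the cubes during $N$ returns in either direction. On a ball of radius $\delta N^{-O(1)}$ about such a point, $\varrho$ and the maps $T^j$ with $|j|\le N$ are $N^{O(1)}$-Lipschitz. This gives (P1) on the cubes. The second hypothesis, together with compactness for return times less than $1$, gives (P2). Both properties survive the identification of each cube with an interval by $\iota$.
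\end{proof}
\end{paragr}

\begin{paragr}\textbf{Horocycle Flows and Linear Flows.}
The horocycle flow $h_t$ of a closed hyperbolic surface satisfies $\|Dh_t\|=O(t^2)$ for $|t|\ge1$. A return to within a small distance $\delta$ at such a time produces a nontrivial element of the surface group with trace $2+O(\delta|t|)$. Therefore $d(h_tz,z)\ge c/|t|$ for some $c>0$.

Proposition~\ref{P:smooth} thus applies to $h_t$ and to $h_t\times h_t$. It also applies to every linear flow on $\T^d$, $d\ge2$, in which some ratio of two frequencies is Diophantine.

\begin{corollary}
The horocycle flow of any closed hyperbolic surface is isomorphic to the geodesic flow of a smooth Finsler two-sphere with exactly two closed geodesics. Among such geodesic flows there are:
\begin{enumerate}
\item[(i)] flows that are mixing of all orders and have countable Lebesgue spectrum;
\item[(ii)] mixing flows that are not loosely Bernoulli; and
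\item[(iii)] for every $d\ge2$, ergodic flows with discrete spectrum of rank $d$.
\end{enumerate}
The same statements hold for Reeb flows with two closed orbits on smooth strictly convex hypersurfaces in $\R^4$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{T:main} to the three examples above. The flow $h_t$ has countable Lebesgue spectrum \cite{Pa53} and is mixing of all orders \cite{Ma78}, and $h_t\times h_t$ is not loosely Bernoulli \cite{Ra79}.
\end{proof}
\end{paragr}

\begin{paragr}\textbf{Rank-One Suspensions.}
The flow need not be smooth to begin with. Let $T$ be a rank-one transformation built by cutting and stacking intervals, with heights $h_n$. Suppose that for some $C$ and all large $n$ we have $h_{n+1}\le h_n^C$, and that the $n$th stack misses measure at most $h_n^{-1/C}$.

Given $N$, use the first stack whose height exceeds a large fixed power of $N$. For $0<|j|\le N$, the map $T^j$ translates all but $2N$ of its levels onto different levels. Excluding points very near the endpoints of levels gives (P1) and (P2). So Theorem~\ref{T:main} realizes every special flow over $T$ under a Lipschitz roof bounded away from zero. This includes the suspensions of the dyadic odometer, of Chacon's map and of the classical staircase transformation.
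\end{paragr}

\begin{paragr}\textbf{A Note on the Hypotheses.}
Zero entropy is necessary in Theorem~\ref{T:main} by \cite{Ka80}. We do not claim that the polynomial bounds are necessary. The hypersurfaces are $C^\infty$, but we prove closeness to $\Sigma_\alpha$ only in $C^2$. This limitation comes from Lemma~\ref{L:start}.
\end{paragr}

\end{document}
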